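\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathbb U}
\newcommand{\PR}{\mathbf P}
\newcommand{\EX}{\mathbf E}
\newcommand{\MM}{\mathbf M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\de}{\mathrm d}
\newcommand{\eps}{\epsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Conformally invariant nested loops in the Riemann sphere\\ are SLE loops}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a random collection of disjoint nested loops in the Riemann sphere whose law is M\"obius invariant, and is also unchanged when one applies a conformal automorphism to the inside of one of the loops. We prove, without assuming any Markov, restriction or regularity property, that these loops are circles or SLE$_\kappa$ loops with $\kappa\le 4$. This gives a converse to the inversion invariance of the full-plane conformal loop ensembles.
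\end{abstract}

\section{Introduction}

The simple conformal loop ensembles CLE$_\kappa$, $\kappa\in(8/3,4]$, were introduced and studied in \cite{Sh,ShW}. Each of them is a conformally invariant law on collections of disjoint non-nested simple loops in a simply connected domain. One gets a nested ensemble by sampling an independent copy inside each loop and iterating, and a full-plane ensemble by letting the domain grow. This construction proceeds from the outside to the inside. Kemppainen and Werner \cite{KW} proved that the outcome is nevertheless invariant under $z\mapsto 1/z$ (see \cite{GMQ} for the non-simple CLEs). Their proof relies on fine properties of SLE curves, such as reversibility and the existence of the Minkowski content.

The iteration makes sense for any conformally invariant law on non-nested loops, and there are a great many such laws. For instance, one can take any packing of a compact hyperbolic surface by Jordan domains, lift it to the disc and put it in a uniformly random position. So, conformal invariance from one side says nothing about what the loops look like. The main goal of this paper is to show that conformal invariance from both sides says everything: {\em it forces the loops to be SLE loops.}

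\medbreak

The known characterizations of SLE and CLE all combine conformal invariance with an assumption that compares different domains:
\begin{itemize}
\item Schramm \cite{Sch} assumes the domain Markov property along an initial piece of the curve. Dub\'edat's commutation relations \cite{Dub} concern several curves of this type.
\item Sheffield and Werner \cite{ShW} assume that when one removes a deterministic set and the loops that it meets, one is left with a copy of the ensemble.
\item Kontsevich and Suhov \cite{KS} consider measures on single loops whose Radon--Nikodym derivative under a change of domain is a prescribed functional of the Brownian loop measure. Such measures were constructed by Werner \cite{W} for $\kappa=8/3$ and by Zhan \cite{Zh} for all $\kappa\le4$; they are the {\em SLE$_\kappa$ loop measures} $\nu_\kappa$. Their uniqueness was proved by Baverez and Jego \cite{BJ}, see also \cite{W,CP,CG}.
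\end{itemize}
Benoist \cite{Ben} asked for a classification of the loop measures that can occur as scaling limits when the Radon--Nikodym derivative is not prescribed, as another explanation of why they come in a one-parameter family. We give such an explanation. Our hypotheses do not compare different domains, and they involve no absolute continuity. We do not even need to assume that the random sets are curves.

\medbreak

Let $\Gamma$ be a random countable collection of disjoint continua (for instance simple loops) in the sphere $\hat\C$, and let $\Gamma_0$ consist of those that separate $0$ from $\infty$. For $K\in\Gamma_0$, let $f_K$ be the conformal map from the unit disc $\U$ onto the component of $\hat\C\setminus K$ that contains $0$, with $f_K(0)=0$ and $f_K'(0)>0$. Let $\Gamma_0^{K,t}$ be obtained from $\Gamma_0$ by applying the {\em twist} $w\mapsto f_K(e^{it}f_K^{-1}(w))$ to all sets that lie in this component. We assume the following:
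\begin{itemize}
\item[(A)] The law of $\Gamma$ is invariant under M\"obius transformations.
\item[(B)] Almost surely $\Gamma_0$ is not empty, and the expected number of its elements with diameter in $[1,2]$ is finite.
\item[(C)] For all $t\in\R$ and all measurable $F\ge0$, \
$\EX\sum_{K\in\Gamma_0}F(K,\Gamma_0^{K,t})=\EX\sum_{K\in\Gamma_0}F(K,\Gamma_0)$.
\end{itemize}
Condition (C) holds as soon as, given a loop and all that lies outside of it, the configuration inside is invariant under the conformal automorphisms of the inside. This conditional law may depend on the loop and on the outside in an arbitrary way.

Let $\nu^e$ and $\nu^i$ be the intensity measures of the outer and inner boundaries of the elements of $\Gamma_0$ (the boundaries of the complementary components that contain $\infty$ and $0$). Let $\nu_0$ be the M\"obius invariant measure on circles.

\begin{theorem}\label{main}
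If (A), (B) and (C) hold, then there is a finite measure $\pi$ on $[0,4]$ such that $\nu^e$ and $\nu^i$ are both equal to the restriction of $\int\nu_\kappa\,\pi(\de\kappa)$ to the loops that separate $0$ from $\infty$. If $\Gamma$ consists of simple loops, then its intensity measure is $\int\nu_\kappa\,\pi(\de\kappa)$.
\end{theorem}

The proof shows that all elements of $\Gamma_0$ share one random value of $\kappa$. Mixtures of CLEs show that this value does not have to be deterministic.

By (A) and (B), $\Gamma_0$ is a doubly infinite nested sequence $(K_j)$, that we order from the outside to the inside. We say that $\Gamma$ is {\em of iterated type} if, seen from a typical element $K_0$ (see Section~\ref{roadmap}), the sets $\tilde K_j=f_{K_{j-1}}^{-1}(K_j)$, $j\ge1$, are i.i.d.\ with a rotation-invariant law, and independent of $(K_j)_{j\le0}$. This implies (C), and it describes the ensembles obtained by iteration. We get the following converse to the main result of \cite{KW}.

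\begin{corollary}\label{converse}
Suppose that $\Gamma$ is of iterated type and satisfies (A) and (B). Then $\pi$ is concentrated on a single value $\kappa$. If $\Gamma$ consists of simple loops, then the law of $\tilde K_1$ is determined by $\kappa$ and by the law of the conformal radius of $\tilde K_1$ seen from $0$.
\end{corollary}

In particular, when $\kappa>8/3$, the loops around the origin are those of a CLE$_\kappa$ if and only if this conformal radius has the law computed in \cite{SSW}.

\medbreak

Our second goal is to show that two sets are already enough. Call {\em hull} a compact connected set $B\subset\C$ with connected complement and with $0$ in its interior. A {\em pair} $(A,B)$ consists of two disjoint sets such that $1/A$ and $B$ are hulls; we consider pairs up to scaling. Its {\em modulus} is the number $m$ such that $\hat\C\setminus(A\cup B)$ is conformally equivalent to $\{1<|z|<e^m\}$. A random pair is {\em conformal} if each of the two sets is conformally invariant given the other one. This means that when one maps the complement of $A$ onto $\U$, fixing $0$, the image of $B$ is rotation-invariant in law and independent of $A$, and that the same is true for the pair $(1/B,1/A)$.

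Let $P_\kappa$ be the law, up to scaling, of the hull bounded by a $\nu_\kappa$ loop around the origin. Let $P_{\kappa,\lambda}$ be this law weighted by $e^{-\lambda\theta}$, where $\theta$ is the electrical thickness (see Section~\ref{shapes}). Let $P^{(k)}_{\kappa,\lambda}$ be the law of $\{w:w^k\in B\}$ when $B$ has law $P_{\kappa,\lambda}$.

\begin{theorem}\label{pairs}
Let $(A,B)$ be a conformal pair whose modulus is an unbounded random variable. Then either $1/A$ and $B$ are almost surely discs centered at the origin, or they both have law $P^{(k)}_{\kappa,\lambda}$ up to scaling, for some integer $k\ge1$, some $\kappa\in[0,4]$ and some $\lambda>\kappa/8-1$. The law of the pair is determined by these parameters and by the law of the modulus.
\end{theorem}

The main new idea is a separation of variables. Take two sets that are many scales apart, and compute the correlation between two functions of their shapes, once by twisting the inner set and once by twisting the outer set. Comparing the two answers gives an identity of the form $a(F)\,b(G)=b(F)\,a(G)$ between linear forms. So $b$ is a multiple of $a$. This is an integration by parts formula, and the constant of proportionality is the central charge. The argument is reminiscent of Maxwell's characterization of the Gaussian law, and of the fact that reversible linear time series are Gaussian \cite{Wei}.

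The rest of the proof shows that this formula determines the law, and that the central charge is at most $1$. Here we build on earlier ideas. The use of Virasoro symmetry to compute moments of Taylor coefficients goes back to \cite{AM,Kir,CP,BJ}. The passage from $c$ to $26-c$ was found for SLE loops in \cite{BJ2}. The Gaussian identity that we use is a relative of Sheffield's quantum zipper \cite{Sh2}.

In Section~2 we collect the facts about hulls and SLE loops that we need. In Section~3 we state the key result (Proposition~\ref{key}) and deduce the three statements above from it. Section~4 contains its proof.

\section{Hulls, shapes and their variations}

\subsection{Shapes of hulls and of pairs}\label{shapes}

For a hull $B$, let
$$\psi_B(\zeta)=e^{\sigma}\zeta\Big(1+\sum_{n\ge1}b_n\zeta^{-n}\Big)$$
be the conformal map from $\{|\zeta|>1\}$ onto $\C\setminus B$, with $\sigma=\sigma(B)$ real. We also write $\beta_n=e^{n\sigma}b_n$. Let $e^{\rho(B)}$ be the conformal radius at $0$ of the component of the interior of $B$ that contains $0$. The {\em electrical thickness} is $\theta=\sigma-\rho\ge0$.

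The {\em shape} of $B$ is its class modulo positive dilations. It is determined by $(b_n)$. Convergence of shapes will mean convergence of $\theta$ and of each $b_n$. We use the following classical facts (see \cite{Pom}). Each $b_n$ is bounded, and $B\subset\{|w|\le4e^\sigma\}$. When $\sigma=0$,
\begin{equation}\label{distortion}
\big|\log|\psi_B(\zeta)/\zeta|\big|\le-2\log(1-|\zeta|^{-1}),\qquad 1-|\zeta|^{-2}\le|\psi_B'(\zeta)|\le(1-|\zeta|^{-2})^{-1}.
\end{equation}
Koebe's distortion theorem and Carath\'eodory's kernel theorem also give the following.
\begin{itemize}
\item[(D)] If $\varphi$ is univalent in the disc of radius $Re^{\sigma(B)}$ around $0$, with $\varphi(0)=0$ and $\varphi'(0)>0$, then the distance between the shapes of $B$ and $\varphi(B)$ tends to $0$ as $R\to\infty$, uniformly in $B$ and $\varphi$.
\end{itemize}

For a pair $(A,B)$, we write $B_1=1/A$ and $B_2=B$, and we put indices $1$ and $2$ on the corresponding quantities. The map $f_A(z)=1/\psi_{B_1}(1/z)$ sends $\U$ onto $\hat\C\setminus A$, and $f_A'(0)=e^{-\sigma_1}$. Set
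$$\tilde B=f_A^{-1}(B),\qquad\tilde A=\psi_B^{-1}(A),\qquad\eps=e^{\sigma_1+\sigma_2}.$$
The modulus $m$ is a function of $\tilde B$, and also a function of $\tilde A$. By Gr\"otzsch's theorem, $\tilde B$ is contained in a disc around $0$ whose radius is smaller than $1$, depends only on $m$, and is at most $4e^{-m}$. Together with Koebe's theorem, this shows that for each $m_0>0$ there is a constant $C$ such that
\begin{equation}\label{epsm}
e^{-m}/16\le\eps\le Ce^{-m}\qquad\hbox{whenever } m\ge m_0 .
\end{equation}

\subsection{Moving a hull by a vector field}\label{variations}

Let $v$ be holomorphic near $B$ with $v(0)=0$, and let $(\varphi_t)$ be its flow. Write $\psi=\psi_B$, and expand $v(\psi)/\psi'=\sum_{j\in\Z}p_j\zeta^{j+1}$ just outside of the unit circle. Goluzin's variational formula \cite[Chapter III, \S3]{Gol}, which is valid for all hulls, states that
\begin{equation}\label{goluzin}
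\frac{\de}{\de t}\Big|_{t=0}\psi_{\varphi_t(B)}(\zeta)=\zeta\psi'(\zeta)\Big(\Re p_0+\sum_{j\ge1}(p_{-j}+\bar p_j)\zeta^{-j}\Big).
\end{equation}
The derivative of $\rho$ is simply $\Re v'(0)$.

A {\em test function of degree} $d\in\Z$ is a finite sum of terms $e^{d\sigma}e^{-s\theta}\Pi$, where $s\ge0$ and $\Pi$ is a polynomial in the $b_n$ and $\bar b_n$. It has {\em spin} $j$ if $G(e^{it}B)=e^{ijt}G(B)$. Thus $\beta_n$ has degree $n$ and spin $n$. Test functions of degree $0$ are bounded continuous functions of the shape.

Let $\partial_vG$ denote the derivative of $G$ along the flow of $v$. Each coefficient in (\ref{goluzin}) involves finitely many $p_j$, and these can be computed on the circle $|\zeta|=2$. Hence, if $G$ has degree $d$ and $v$ is holomorphic on $\{|w|\le5e^\sigma\}$,
\begin{equation}\label{bound}
|\partial_vG|\le C_G\,e^{(d-1)\sigma}\sup_{|w|\le5e^\sigma}|v(w)|.
\end{equation}
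For $n\ge1$, define the derivations $L_n$ and $\bar L_n$ by
$$\partial_vG=\tau L_nG+\bar\tau\bar L_nG\qquad\hbox{when } v(w)=\tau w^{n+1},\ \tau\in\C.$$
They map test functions to test functions and increase the degree by $n$. The spin is increased by $n$ under $L_n$, and decreased by $n$ under $\bar L_n$. Note that $L_n\theta=L_n\sigma$, and that $L_n\bar G$ is the conjugate of $\bar L_nG$.

At a hull with $\sigma=0$, if $\psi^{n+1}/\psi'=\sum_{j\le n}p_j\zeta^{j+1}$, then (\ref{goluzin}) reads
$$L_n\psi=\psi^{n+1}-\psi'\Big(\frac{p_0}2\zeta+\sum_{j=1}^np_j\zeta^{j+1}\Big),\qquad
\bar L_n\psi=\psi'\Big(\frac{\bar p_0}2\zeta+\sum_{j=1}^n\bar p_j\zeta^{1-j}\Big).$$
In particular, with $p=(3b_1^2+4b_2)/2$,
\begin{equation}\label{L12}
\begin{aligned}
L_1\psi&=\psi^2-(\zeta^2+b_1\zeta)\psi', &\qquad \bar L_1\psi&=(1+\bar b_1\zeta)\psi',\\
L_2\psi&=\psi^3-(\zeta^3+3b_1\zeta^2+p\zeta)\psi', &\qquad \bar L_2\psi&=(\zeta^{-1}+3\bar b_1+\bar p\zeta)\psi'.
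\end{aligned}
\end{equation}
Reading off coefficients gives the following three facts, where $G_k=e^{-k\sigma}\bar b_k$.
\begin{enumerate}
\item[(i)] $L_1\sigma=\beta_1$, \ $L_2\sigma=(3\beta_1^2+4\beta_2)/2$, \ $L_1\beta_1=\beta_1^2+3\beta_2$, \ and $L_1G_1=1-2|b_1|^2$.
\item[(ii)] $L_k\beta_j-(j+2k)\beta_{j+k}$ is a polynomial in $\beta_1,\dots,\beta_{j+k-1}$, homogeneous of degree $j+k$.
\item[(iii)] $L_kG_k=1$ at every hull with $b_1=\dots=b_k=0$, and $L_2G_2=1$ at every disc.
\end{enumerate}

\subsection{The SLE loop measures}\label{sle}

For $\kappa\in(0,4]$, let $c(\kappa)=(6-\kappa)(3\kappa-8)/(2\kappa)$. This is a bijection from $(0,4]$ onto $(-\infty,1]$. We identify a loop around the origin with the hull that it bounds, and we use three known facts.
\begin{itemize}
\item The measure $\nu_\kappa$ is M\"obius invariant \cite{Zh}. We normalize it so that its restriction to the loops that separate $0$ from $\infty$ is $\de\sigma\otimes P_\kappa$, where $P_\kappa$ is a probability measure on shapes.
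\item $e^{-\lambda\theta}$ is integrable under $P_\kappa$ if and only if $\lambda>\kappa/8-1$ \cite[Theorem 1.3]{ACSW}.
\item The conformal restriction property of $\nu_\kappa$ has the following infinitesimal form \cite[Theorem 1.1 and Proposition 1.2]{GQW}, see also \cite{BJ}. If $H=\chi_1(\rho)\chi_2(\sigma)\Pi$, where $\chi_1,\chi_2$ are smooth with compact support and $\Pi$ is a polynomial in the $b_n$ and $\bar b_n$, then
\begin{equation}\label{sleibp}
\int L_1H\,\de\nu_\kappa=0,\qquad\int L_2H\,\de\nu_\kappa=-\frac{c(\kappa)}2\int\beta_2H\,\de\nu_\kappa .
\end{equation}
\end{itemize}
The first two facts also hold for $\kappa=0$. Under $P_0$, the hull is a disc, $b_1$ is uniform in $\U$, and $e^{-\theta}=1-|b_1|^2$. Since $\theta$ is invariant under the inversion of loops, so is each $P_{\kappa,\lambda}$.

Let $P$ be a rotation-invariant law on shapes, and write $\av{\cdot}$ for the expectation under $P$. We consider the following two properties, where $G$ ranges over the test functions of degree $-1$ in the first one and of degree $-2$ in the second one:
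\begin{align}
\av{L_1G}&=\lambda\av{G\,L_1\sigma},\label{I1}\\
\av{L_2G}&=\lambda\av{G\,L_2\sigma}-\frac c2\av{\beta_2G}.\label{I2}
\end{align}
By rotation invariance, only test functions of spin $-1$ and $-2$ respectively matter.

\begin{lemma}\label{tilt}
For $\kappa\in(0,4]$, the law $P_\kappa$ satisfies (\ref{I1}) and (\ref{I2}) with $(c,\lambda)=(c(\kappa),0)$. If $P$ satisfies them with $(c,\lambda)$, and if $s\ge0$, then the law proportional to $e^{-s\theta}P$ satisfies them with $(c,\lambda+s)$.
\end{lemma}

\begin{proof}
Since $L_n\rho=0$, and $\rho\le\sigma$ is bounded above on the support of $\chi_2$, dominated convergence allows us to take $\chi_1(\rho)=e^{s\rho}$ in (\ref{sleibp}). So (\ref{sleibp}) holds for $H=\chi(\sigma)G$, where $G$ is a test function of degree $-n$ and $n\in\{1,2\}$. Now $L_nH=\chi'(\sigma)\,G\,L_n\sigma+\chi(\sigma)L_nG$, and the first term disappears when we integrate over $\sigma$. The second claim follows from $L_n(e^{-s\theta}G)=e^{-s\theta}(L_nG-s\,G\,L_n\sigma)$.
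\end{proof}

\section{Twists and chains of nested sets}

\subsection{Twist-invariant pairs}

The {\em inner twist} and the {\em outer twist} of angle $t$ map a pair $(A,B)$ to
$$(A,f_A(e^{it}\tilde B))\qquad\hbox{and}\qquad(\psi_B(e^{it}\tilde A),B)$$
respectively. They commute with dilations and preserve the modulus. A random pair is {\em twist-invariant} if its law is invariant under all of them. This remains true when one conditions on an event that depends only on $m$. The core of the paper is the following fact, whose proof we defer to Section~\ref{proofkey}.

\begin{proposition}\label{key}
Let $P^1$ and $P^2$ be two laws on shapes of hulls. Suppose that there is a sequence of twist-invariant pairs along which $m\to\infty$ in probability, and the joint law of the shapes of $B_1$ and $B_2$ converges to $P^1\otimes P^2$. Then $P^1=P^2$, and this law is either the Dirac mass at the centered disc or one of the laws $P^{(k)}_{\kappa,\lambda}$. When $k=1$, one has $\av{|b_1|^2}=1/(\lambda+2)$.
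\end{proposition}

\subsection{From the proposition to Theorem \ref{main}}\label{roadmap}

For $K\in\Gamma_0$, let $A(K)$ and $B(K)$ be the complements of the components of $\hat\C\setminus K$ that contain $0$ and $\infty$ respectively. Define a measure on sequences indexed by $\Z$ by
$$\MM=\EX\sum_{j\in\Z}\delta_{(K_{j+i})_{i\in\Z}}.$$
It is invariant under the shift and under dilations. By (B), it is therefore equal to $a\,\de\sigma\otimes\PR$, where $\sigma=\sigma(B(K_0))$, $a\in(0,\infty)$, and $\PR$ is a probability measure on sequences modulo dilations. By the translation invariance of Lebesgue measure, $a$ and $\PR$ do not change if one replaces $\sigma$ by any other logarithmic size of the sequence. Consequently, every symmetry of $\MM$ that commutes with dilations is a symmetry of $\PR$. In particular $\PR$ is stationary. It is the law of $\Gamma_0$ {\em seen from a typical element}.

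By (C), $\PR$ is invariant under the twists of the inside of any $K_j$. By (A), it is invariant under $(K_j)\mapsto(1/K_{-j})$, hence also under the twists of the outside of any $K_j$.

\medbreak
\noindent{\em Step 1: Ergodic components.}
Let $\Theta=(\Theta^1,\Theta^2)$ be the conditional laws of the shapes of $1/A(K_0)$ and $B(K_0)$ given the shift-invariant $\sigma$-field. By Birkhoff's theorem, $\Theta$ is almost surely the limit of the empirical distributions of these shapes over $1\le j\le n$. It is also the limit over $-n\le j\le-1$.

The second description shows that twisting the inside of $K_0$ does not change $\Theta$. The first one shows that twisting the outside of $K_N$ does not change it either. So, for almost every value of $\Theta$ and all $N\ge1$, the conditional law of the pair $(A(K_0),B(K_N))$ is invariant under the inner and outer twists of almost every angle. The angles that preserve a measure form a group, so this conditional law is twist-invariant.

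Fix such a value of $\Theta$, choose $N$ uniformly in $\{1,\dots,n\}$, and let $n\to\infty$. The modulus tends to infinity in probability, because $K_N$ shrinks to the origin. The joint law of the two shapes tends to $\Theta^1\otimes\Theta^2$, because the empirical distribution of the second shape converges almost surely to the constant $\Theta^2$. Hence Proposition~\ref{key} applies to $(\Theta^1,\Theta^2)$.

\medbreak
\noindent{\em Step 2: $k=1$ and $\lambda=0$.}
Let $\varphi_\tau(w)=w/(1-\tau w)$. We view $\Theta^2$ as a function of $\Gamma$, computed from the small elements of $\Gamma_0$. By (D), it is the same for $\Gamma$ and for $\varphi_\tau(\Gamma)$. Let $\omega$ be a bounded function of $\Theta^2$, and let $H=\chi(\sigma)G_1$ with $\chi$ smooth and compactly supported. For small $\tau$, a continuum contained in a fixed disc separates $0$ from $\infty$ if and only if its image under $\varphi_\tau$ does. Therefore, by (A), the expectation of $\omega\sum_KH(\varphi_\tau(B(K)))$ does not depend on $\tau$ near $0$, where the sum is over the $K\in\Gamma_0$ that lie in a large fixed disc.

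We can differentiate at $\tau=0$, thanks to (B) and (\ref{bound}). As in Lemma~\ref{tilt}, the term with $\chi'$ disappears. We obtain that $\omega\,\Theta^2(L_1G_1)$ has mean zero under $\PR$, for all $\omega$. By (i), this says that $\Theta^2(|b_1|^2)=1/2$ almost surely. This excludes the centered disc and the case $k\ge2$, for which $b_1=0$, and it gives $\lambda=0$.

\medbreak
We have shown that $\Theta^1=\Theta^2=P_\kappa$ for some random $\kappa\in[0,4]$. Recall that $P_\kappa$ is invariant under inversion. The first claim of Theorem~\ref{main} follows, with $\pi$ equal to $a$ times the law of $\kappa$ under $\PR$. If $\Gamma$ consists of simple loops, then by (A), its intensity measure agrees with $\int\nu_\kappa\,\pi(\de\kappa)$ on the loops that separate any two given points. Every loop separates two rational points, so the two measures are equal.\qed

\subsection{Conformal pairs and their annular regions}

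We now prove the first claim of Theorem~\ref{pairs}. A conformal pair is twist-invariant. Let $P^1$ and $P^2$ be the laws of its two shapes. Since $m$ is a function of $\tilde B$ and a function of $\tilde A$, it is independent of each of the two shapes.

Condition on $\{m\ge T\}$ and let $T\to\infty$. The shape of $B_1$ still has law $P^1$ and is still independent of $\tilde B$. The shape of $B$ still has law $P^2$, and by (D) it is uniformly close to that of $\tilde B$. So the joint law of the shapes of $B_1$ and $B_2$ tends to $P^1\otimes P^2$, and Proposition~\ref{key} applies.

\medbreak

The second claim relies on an exact relation between the modulus and the conformal radius $r=e^{\rho(\tilde B)}$. For CLE loops, this relation was found in \cite{ALS} when $\kappa=4$ and in \cite{ARS} for general $\kappa$, using the Gaussian free field and Liouville quantum gravity. It turns out to be a consequence of the symmetries alone.

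\begin{lemma}\label{radius}
For any conformal pair, $-\log r-m$ is independent of $m$ and has the same law as $\theta(B)$.
\end{lemma}

\begin{proof}
Let $\Psi$ map $\{1<|z|<e^m\}$ conformally onto $\hat\C\setminus(A\cup B)$, with the unit circle corresponding to $B$. The mean value $x$ of $\log|\Psi(z)/z|$ on a circle around $0$ does not depend on the circle. Write $\Psi=\psi_B\circ\Psi_1$. The mean value of $\log|\Psi_1(z)/z|$ is $0$, because $|\Psi_1|\to1$ at the unit circle. Hence $x-\sigma_2$ is the mean of $u(\Psi_1(z))$ on $|z|=e^{m/2}$, where
$$u(\zeta)=\log|\psi_B(\zeta)/\zeta|-\sigma_2$$
is harmonic and vanishes at infinity. By Gr\"otzsch's theorem and (\ref{distortion}), $x-\sigma_2$ is bounded when $m$ stays in a compact interval $I\subset(0,\infty)$.

An outer twist replaces $\Psi_1$ by $e^{it}\Psi_1$ and does not change $u$. So $x-\sigma_2$ has mean zero along each orbit of the outer twists. The same argument for the map $z\mapsto1/\Psi(e^m/z)$ shows that $-x-m-\sigma_1$ has mean zero along each orbit of the inner twists. Adding up, we get
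\begin{equation}\label{meanzero}
\EX\big[(\log\eps+m)\,\omega\,\ind_{m\in I}\big]=0
\end{equation}
for every bounded $\omega$ that is invariant under both kinds of twists.

Let $\varpi=e^{\rho_1+\rho_2}$, and let $r^*$ be the analog of $r$ for the pair $(1/B,1/A)$. Then
\begin{equation}\label{varpi}
\varpi=\eps\,e^{-\theta_1-\theta_2}=e^{-\theta_1}r=e^{-\theta_2}r^*,
\end{equation}
so that $\varpi$ is invariant under both kinds of twists. For $s\ge0$, let $\ell_i(s)=\EX[e^{-s\theta_i}]$ and $J(s)=\EX[(\varpi e^m)^s\ind_{m\in I}]$. By (\ref{meanzero}), and then by (\ref{varpi}) and independence, we get for $s>0$ that
$$J'(s)=-\EX\big[(\theta_1+\theta_2)(\varpi e^m)^s\ind_{m\in I}\big]=\Big(\frac{\ell_1'(s)}{\ell_1(s)}+\frac{\ell_2'(s)}{\ell_2(s)}\Big)J(s).$$
Hence $J(s)=J(0)\ell_1(s)\ell_2(s)$. On the other hand, $J(s)=\ell_1(s)\,\EX[(re^m)^s\ind_{m\in I}]$. It follows that $\EX[(re^m)^s\ind_{m\in I}]=J(0)\ell_2(s)$ for all $s$ and $I$, which is the claim.
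\end{proof}

\begin{lemma}\label{kernel}
Suppose that both shapes of a conformal pair have law $P_{\kappa,\lambda}$. Then the law of the pair is determined by $\kappa$, $\lambda$ and the law of $m$.
\end{lemma}

\begin{proof}
Let $f$, $g$ and $\tilde g$ be the conformal maps from $\U$ onto $\hat\C\setminus A$, the interior of $B$ and the interior of $\tilde B$ that fix $0$, each divided by its derivative at $0$ (which we take positive). Then $g=f(r\tilde g)/r$.

Give degree $n$ to the coefficient of $z^{n+1}$ and to its conjugate. If $\Pi$ is a monomial in these coefficients, then $\Pi(g)$ is the sum of $\Pi(\tilde g)$ and of finitely many terms $r^d\,\Pi'(f)\,\Pi''(\tilde g)$, where $d\ge1$ and $\Pi''$ has a smaller degree than $\Pi$. We compute $\EX[\varpi^s\Pi(g)]$ using each of the last two expressions in (\ref{varpi}). By independence,
$$\EX[(r^*)^s]\,\EX[e^{-s\theta_2}\Pi(g)]=\ell_1(s)\,\EX[r^s\Pi(\tilde g)]+\sum\EX[e^{-s\theta_1}\Pi'(f)]\,\EX[r^{s+d}\Pi''(\tilde g)].$$
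The laws of $(\theta_1,f)$ and $(\theta_2,g)$ are known, and Lemma~\ref{radius} gives the law of $r^*$. By induction on the degree, all moments $\EX[r^s\Pi(\tilde g)]$ with $s\ge0$ are determined. The variables are bounded, so this determines the law of $(r,\tilde g)$, and therefore that of the Jordan domain $\tilde B$. Finally, $\tilde B$ is independent of the shape of $A$.
\end{proof}

This completes the proof of Theorem~\ref{pairs} when $k=1$. When $k\ge2$, both sets are invariant under the rotation of angle $2\pi/k$. Their images under $w\mapsto w^k$ form a conformal pair with modulus $km$ and shapes of law $P_{\kappa,\lambda}$, and this pair determines $(A,B)$. The case of centered discs is trivial.

\begin{proof}[Proof of Corollary \ref{converse}]
By (D), $\Theta^2$ is also the limit of the empirical distributions of the shapes of the sets $f_{K_0}^{-1}(B(K_j))$. It is therefore a shift-invariant function of the i.i.d.\ sequence $(\tilde K_j)_{j\ge1}$, so it is deterministic. The pair $(A(K_0),B(K_1))$ is conformal: one half of the definition is the hypothesis, and the other half follows by inversion. By Lemma~\ref{radius}, $\kappa$ and the law of $r$ determine the law of $m$. We conclude with Lemma~\ref{kernel}.
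\end{proof}

\subsection{Examples and remarks}

\begin{itemize}
\item The full-plane nested CLE$_\kappa$ is of iterated type and satisfies (A) and (B) by \cite{KW}. The parameter given by Corollary~\ref{converse} is $\kappa$, by \cite[Theorem 1.1]{ACSW}. If one erases each loop independently with a fixed probability, then (A), (B) and (C) still hold. So they identify the loops, but they cannot imply that $\Gamma$ is a CLE.

\item The closures of the clusters of the full-plane SLE$_{8/3}$ loop soup of \cite{KW} are not loops, but they satisfy (A), (B) and (C). For this example, the identity $\nu^e=\nu^i$ is the central step of \cite{KW}. In our proof, the equality $P^1=P^2$ does not use any property of SLE.

\item All values of $k$, $\kappa\in(0,4]$ and $\lambda>\kappa/8-1$ occur in Theorem~\ref{pairs}. Let $\Lambda^*$ be the normalized Brownian loop measure of \cite{FL}. Consider the measure
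$$\varpi^\lambda\,w(m)\,e^{c(\kappa)\Lambda^*(\gamma,\gamma')/2}\,\nu_\kappa(\de\gamma)\,\nu_\kappa(\de\gamma')$$
on pairs bounded by two disjoint nested loops around $0$. By the conformal restriction property \cite{Zh} and (\ref{varpi}), each loop is conformally invariant given the other one, and each shape has a law proportional to $e^{-\lambda\theta}P_\kappa$. By the estimate of $\Lambda^*$ for small hulls in \cite{FL}, the mass modulo dilations is finite for a suitable $w\ge0$ with unbounded support. Taking $k$-th roots gives the other values of $k$.

\item We leave two questions open. We do not know whether the classification of Theorem~\ref{pairs} holds when the modulus is bounded, nor whether values $\kappa\in(0,8/3]$ can occur for the ensembles of Theorem~\ref{main}.
\end{itemize}

\section{Proof of Proposition \ref{key}}\label{proofkey}

\subsection{Two expansions of the same correlation}

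We condition each pair in the sequence on an event $\{T\le m\le T'\}$ whose probability tends to $1$, with $T\to\infty$. We can therefore assume, by (\ref{epsm}), that $\eps$ is bounded away from $0$ for each pair, and that it tends to $0$ uniformly along the sequence.

When $F$ and $G$ are test functions of the same degree $d$, the product $F(B_1)G(B_2)$ is invariant under dilations of the pair, and it is bounded by a constant times $\eps^d$. We set
$$[F,G]=\EX\big[F(B_1)G(B_2)\big].$$
If $d=0$, then $[F,G]\to\av F_1\av G_2$, where $\av\cdot_i$ is the expectation under $P^i$.

The inner twists are the flow of $iV$, where $V(w)=zf_A'(z)$ for $z=f_A^{-1}(w)$. Write
$$V(w)=w+\sum_{n\ge1}V_n\,w^{n+1}.$$
In terms of $\psi=\psi_{B_1}$, the $V_n$ are defined by $\zeta\psi'(\zeta)=\psi(\zeta)+\sum_{n\ge1}V_n\psi(\zeta)^{1-n}$. So $V_n$ is a polynomial in $\beta_1,\dots,\beta_n$, of degree $n$ and spin $n$, evaluated at $B_1$. One finds that
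$$V_1=-\beta_1,\qquad V_2=-2\beta_2,\qquad\hbox{and}\quad V_k=-k\beta_k\ \hbox{ if } b_1=\dots=b_{k-1}=0.$$
By Koebe's theorem, $|V_n|\le C(8e^{\sigma_1})^n$.

\begin{lemma}\label{expansion}
The laws $P^1$ and $P^2$ are rotation-invariant. For $n\ge1$ and test functions $F$ and $G$ of degree $-n$ and spin $-n$, the quantity
\begin{equation}\label{sym}
\sum_{j_1+\dots+j_q=n}\frac{\av{V_{j_1}\cdots V_{j_q}F}_1\,\av{L_{j_q}\cdots L_{j_1}G}_2}{n\,(n-j_1)\cdots(n-j_1-\dots-j_{q-1})}
\end{equation}
does not change when one exchanges $(F,P^1)$ and $(G,P^2)$. The sum is over all $q\ge1$ and all positive integers $j_1,\dots,j_q$.
\end{lemma}

\begin{proof}
Let $F$ and $G$ have degree $d\le0$, and let $G$ have spin $j$. We differentiate the invariance of $[F,G]$ under inner twists. This is legitimate by (\ref{bound}), and it gives $\EX[F(B_1)\,\partial_{iV}G(B_2)]=0$.

On $\{|w|\le5e^{\sigma_2}\}$, the terms of $V$ with $n>-d$ add up to $O(e^{\sigma_2}\eps^{1-d})$. By (\ref{bound}), they contribute $O(\eps)$ to $F(B_1)\,\partial_{iV}G(B_2)$. Hence
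\begin{equation}\label{rec}
-j\,[F,G]=\sum_{n=1}^{-d}\Big([V_nF,L_nG]-[\bar V_nF,\bar L_nG]\Big)+o(1).
\end{equation}
Taking $d=0$ and $F=1$ shows that $\av G_2=0$ when $j\ne0$. So $P^2$ is rotation-invariant, and so is $P^1$ by symmetry.

We claim that $[F,G]\to0$ whenever $j<d\le0$. We have just seen this for $d=0$. The general case follows from (\ref{rec}) by induction on $-d$, because $L_nG$ and $\bar L_nG$ again have a spin smaller than their degree.

Now suppose that $j=d<0$. By the claim, the terms with $\bar L_n$ in (\ref{rec}) tend to $0$. The function $L_nG$ again has its spin equal to its degree. Iterating (\ref{rec}), we see that $[F,G]$ converges to (\ref{sym}). The outer twists give the same limit with the two sides exchanged.
\end{proof}

From now on, we only use the conclusion of Lemma~\ref{expansion}.

\subsection{Separation of variables}

If all $b_n$ vanish almost surely under both laws, we are in the case of centered discs. Otherwise, let $k$ be the smallest index such that $b_k$ is not almost surely zero under one of them, say under $P^1$. For $n=k$, only the term with $q=1$ survives in (\ref{sym}), and we get
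\begin{equation}\label{rank1}
\av{\beta_kF}_1\av{L_kG}_2=\av{L_kF}_1\av{\beta_kG}_2 .
\end{equation}
Take $F=G_k$, for which $\av{\beta_kF}_1=\av{|b_k|^2}_1>0$. This gives a constant $\lambda$ such that
\begin{equation}\label{Ik}
\av{L_kG}_2=\lambda\av{\beta_kG}_2\qquad\hbox{for all } G \hbox{ of degree } -k.
\end{equation}
If $b_k$ were zero almost surely under $P^2$, then by (iii), the choice $G=G_k$ would give $1=0$. So $\av{|b_k|^2}_2>0$. Taking $G=G_k$ in (\ref{rank1}) then shows that $P^1$ satisfies (\ref{Ik}) too, with the same $\lambda$.

We will use the following observation twice, for either of the two laws.
\begin{itemize}
\item[($*$)] If $b_j=0$ almost surely, then $L_k\beta_j=0$ almost surely.
\end{itemize}
To see this, apply (\ref{Ik}) to $G=\beta_jH$ with $H$ of degree $-k-j$. This gives $\av{H\,L_k\beta_j}=0$, and we can choose $H$ to be $e^{-2(k+j)\sigma}$ times the conjugate of $L_k\beta_j$.

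\medbreak
\noindent{\em Reduction to $k=1$.}
We claim that $b_n=0$ almost surely whenever $k$ does not divide $n$. This holds for $n<k$. For $n>k$, we use induction, applying ($*$) and (ii) with $j=n-k$. Every monomial of $L_k\beta_j$ other than $\beta_n$ contains a factor $\beta_i$ such that $i<n$ and $k$ does not divide $i$, and the claim follows.

So the hulls are invariant under the rotation of angle $2\pi/k$. Consider their images under $w\mapsto w^k$. This map multiplies $\sigma$ and $\theta$ by $k$. A test function of the image, of degree and spin $-n$, is the restriction to symmetric hulls of a test function of degree and spin $-nk$. The operator $L_{nk}$ becomes $kL_n$, the function $V_{nk}$ becomes $V_n$, and the other $V_j$ vanish. Therefore the laws of the images again satisfy the conclusion of Lemma~\ref{expansion}, and their first coefficient $kb_k$ is not almost surely zero.

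{\bf We can thus assume from now on that $k=1$.} Then (\ref{Ik}) is (\ref{I1}). Taking $G=G_1$ and using (i), we get $(\lambda+2)\av{|b_1|^2}=1$. In particular, $\lambda$ is real.

\medbreak
\noindent{\em The second relation.}
Let $G$ have degree $-2$ and spin $-2$. Apply (\ref{I1}) to $L_1G$ and to $\beta_1G$. By (i), under either law,
$$\av{L_1^2G}=\lambda\av{\beta_1L_1G}=\lambda\av{L_1(\beta_1G)}-\lambda\av{G\,L_1\beta_1}=(\lambda^2-\lambda)\av{\beta_1^2G}-3\lambda\av{\beta_2G}.$$
For $n=2$, twice the quantity (\ref{sym}) is $\av{\beta_1^2F}_1\av{L_1^2G}_2-2\av{\beta_2F}_1\av{L_2G}_2$. We insert the previous formula, and write $\tilde L_2=L_2-\frac{3\lambda}2\beta_1^2$. The symmetry of (\ref{sym}) becomes
\begin{equation}\label{rank2}
\av{\beta_2F}_1\av{\tilde L_2G}_2=\av{\tilde L_2F}_1\av{\beta_2G}_2 .
\end{equation}

If $b_2=0$ almost surely under one of the laws, then this law is supported on discs. Indeed, for $j\ge2$, the polynomial $L_1\beta_j$ has no term in $\beta_1^{j+1}$, because the flow of $w^2$ maps discs to discs. So ($*$) and (ii) give $b_{j+1}=0$ by induction on $j\ge2$. In that case, (\ref{rank2}) with $F=G=G_2$ and (iii) show that $b_2=0$ almost surely under the other law as well. We are left with two cases:
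\begin{itemize}
\item Case 1: Both laws are supported on discs and satisfy (\ref{I1}) with the same $\lambda$.
\item Case 2: $\av{|b_2|^2}>0$ under both laws. We then take $F=G_2$ or $G=G_2$ in (\ref{rank2}), and recall the value of $L_2\sigma$. We get that both laws satisfy (\ref{I1}) and (\ref{I2}), with the same $\lambda$ and the same $c\in\C$.
\end{itemize}

\subsection{The two relations determine the law}

From now on $\sigma=0$, so that $\psi=\zeta+b_1+b_2\zeta^{-1}+\cdots$. Let $\cH=\C[b_1,b_2,\dots]$, graded by giving degree $n$ to $b_n$, and let $\cH_n$ be its part of degree $n$. We define derivations of $\cH$ through their action on the coefficients of $\psi$:
$$T_k\psi=\zeta^{1-k}\psi'\quad(k\ge1),\qquad N\psi=\psi-\zeta\psi',\qquad R_k\psi=v_k(\psi)-\zeta^{k+1}\psi'\quad(k=1,2),$$
where
$$v_1(w)=w^2-2b_1w,\qquad v_2(w)=w^3-3b_1w^2+(3b_1^2-4b_2)w.$$
These polynomials are chosen so that $R_k\psi$ has no positive power of $\zeta$. The derivation $N$ multiplies by the degree, $T_k$ lowers the degree by $k$, and $R_k$ raises it by $k$. Up to normalization, these are Kirillov's vector fields \cite{Kir}. Finally, set $h=1+\lambda/2$ and $c^*=26-c$, and define
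$$W_1=2hb_1-R_1,\qquad W_2=\Big(4h+\frac{c^*}2\Big)b_2-3hb_1^2-R_2 .$$

\begin{lemma}\label{adjoint}
Let $P$ be rotation-invariant, and write $(F,G)=\av{F\bar G}$ for $F,G\in\cH$. If $P$ satisfies (\ref{I1}), then $(W_1F,G)=(F,T_1G)$. If it also satisfies (\ref{I2}), then $(W_2F,G)=(F,T_2G)$.
\end{lemma}

\begin{proof}
Let $\bar T_k$ and $\bar N$ be the conjugate derivations, acting on the $\bar b_n$. Set $D_k=R_k+\bar T_k$. The coefficients $b_n$ are those of $e^{-\sigma}\psi_B$, so (\ref{L12}) shows that on polynomials in the $b_n$ and $\bar b_n$,
$$L_1=D_1+b_1(N-\bar N),\qquad L_2=D_2+3b_1D_1+p\,(N-\bar N).$$
Note that $N-\bar N$ multiplies by the spin.

Apply (\ref{I1}) to $e^{-\sigma}\Pi$, where $\Pi$ is a polynomial of spin $-1$. This gives
\begin{equation}\label{K1}
\av{D_1\Pi}=(\lambda+2)\av{b_1\Pi}=2h\av{b_1\Pi}.
\end{equation}
Apply (\ref{I2}) to $e^{-2\sigma}\Pi$, where $\Pi$ has spin $-2$. This gives
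$$\av{D_2\Pi}+3\av{b_1D_1\Pi}=(\lambda+4)\av{p\,\Pi}-\frac c2\av{b_2\Pi}.$$
Since $R_1b_1=3b_2-b_1^2$, formula (\ref{K1}) for $b_1\Pi$ reads $\av{b_1D_1\Pi}=\av{((2h+1)b_1^2-3b_2)\Pi}$. Also, $(\lambda+4)p=(h+1)(3b_1^2+4b_2)$. Hence
\begin{equation}\label{K2}
\av{D_2\Pi}=\Big\langle\Big(\Big(4h+13-\frac c2\Big)b_2-3hb_1^2\Big)\Pi\Big\rangle .
\end{equation}
For all other spins, both sides of (\ref{K1}) and (\ref{K2}) vanish. It remains to take $\Pi=F\bar G$.
\end{proof}

We can now settle Case 1. Apply (\ref{K1}) to $\Pi=b_1^{n-1}\bar b_1^{\,n}$. Since $b_2=0$, we get
$$(n+1+\lambda)\av{|b_1|^{2n}}=n\av{|b_1|^{2n-2}}.$$
These moments tend to $0$, because $|b_1|<1$ almost surely. So $\lambda>-1$, and $b_1$ has a density proportional to $(1-|b_1|^2)^\lambda$. This means that $P^1=P^2=P_{0,\lambda}$.

In Case 2, we use the following lemma.

\begin{lemma}\label{unique}
Suppose that $P$ is rotation-invariant and satisfies (\ref{I1}) and (\ref{I2}), with $\lambda$ real. Then $c$ is real, $\cH_n=W_1\cH_{n-1}+W_2\cH_{n-2}$ for all $n\ge1$, and $P$ is determined by $(c,\lambda)$.
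\end{lemma}

\begin{proof}
We have $(W_21,W_21)=(1,T_2W_21)$ and $T_2W_21=4h+c^*/2$. So $c$ is real.

A polynomial that is killed by $T_1$ and $T_2$ is constant. Indeed, it is killed by all $T_k$, because $[T_1,T_k]$ is a non-zero multiple of $T_{k+1}$ for $k\ge2$. And if $b_k$ is the last variable on which a polynomial depends, then $T_k$ acts on it as $\partial/\partial b_k$.

The spaces $\cH_n$ are orthogonal, by rotation invariance. Suppose that $(\cdot,\cdot)$ is non-degenerate on $\cH_j$ for all $j<n$, which is true for $n=1$. Let $G\in\cH_n$ be orthogonal to $W_1\cH_{n-1}+W_2\cH_{n-2}$. By Lemma~\ref{adjoint}, $T_1G=T_2G=0$, so $G=0$. It follows that this subspace is all of $\cH_n$, and that the form is non-degenerate on $\cH_n$.

Lemma~\ref{adjoint} now expresses the form on $\cH_n$ in terms of the form in lower degrees. By induction, all joint moments of the bounded variables $b_n$ and $\bar b_n$ are determined.
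\end{proof}

\subsection{A Gaussian identity and the central charge}

It remains to see that $c\le1$. We first compare $\cH$ with the standard oscillator representation of the Virasoro algebra (see \cite{KR}); we check by hand what we need.

Choose complex numbers $Q$, $a$ and $a^*$ such that
$$c^*=1+6Q^2,\qquad a+a^*=2Q,\qquad aa^*=4h.$$
Define $M_n\in\cH_n$ and $C_{ij}\in\cH_{i+j}$ by
\begin{align*}
M(\zeta)&=\frac12\Big(Q\log\psi'(\zeta)-a\log\frac{\psi(\zeta)}\zeta\Big)=\sum_{n\ge1}M_n\zeta^{-n},\\
C(\zeta,\eta)&=-\frac12\log\frac{\psi(\zeta)-\psi(\eta)}{\zeta-\eta}=\sum_{i,j\ge1}C_{ij}\zeta^{-i}\eta^{-j}.
\end{align*}
Let $\cF=\C[X_1,X_2,\dots]$, where $X_n$ has degree $n$. Define a linear map $\Phi:\cF\to\cH$, which preserves degrees, by the identity of formal series in $u=(u_n)$
$$\Phi\big(e^{\sum u_nX_n}\big)=e^{S(u)},\qquad S(u)=\sum_nu_nM_n+\frac12\sum_{i,j}C_{ij}u_iu_j .$$
For $k=1,2$, with $\partial_n=\partial/\partial X_n$ and $e_k=k((1-k)Q-a^*)$, set
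\begin{align*}
\hat T_k&=-\sum_{n\ge1}nX_n\partial_{n+k}+\tfrac12\big((1-k)Q-a\big)\partial_k+\tfrac14\ind_{k=2}\,\partial_1^2,\\
\hat W_k&=-\sum_{n\ge1}(n+k)X_{n+k}\partial_n+e_kX_k+\ind_{k=2}\,X_1^2 .
\end{align*}

\begin{lemma}\label{fock}
For $k=1,2$, one has $T_k\Phi=\Phi\hat T_k$ and $W_k\Phi=\Phi\hat W_k$. Under the assumptions of Lemma~\ref{unique}, $\Phi$ is a bijection.
\end{lemma}

\begin{proof}
We apply both sides to $e^{\sum u_nX_n}$. Then $\partial_n$ becomes multiplication by $u_n$, and $X_n$ becomes $\partial/\partial u_n$. The first identity is equivalent to
$$T_kM=\zeta^{1-k}M'+\tfrac12\big((1-k)Q-a\big)\zeta^{-k},\qquad T_kC=(\zeta^{1-k}\partial_\zeta+\eta^{1-k}\partial_\eta)C+\frac{\ind_{k=2}}{2\zeta\eta}.$$
Both formulas follow from $T_k\psi=\zeta^{1-k}\psi'$ by the chain rule.

With $S_n=\partial S/\partial u_n$, the second identity is equivalent to
\begin{equation}\label{ward}
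W_k1-R_kS=-\sum_{n\ge1}(n+k)u_nS_{n+k}+e_kS_k+\ind_{k=2}\,(C_{11}+S_1^2).
\end{equation}
Let $[\,\cdot\,]_-$ keep the terms in which every variable has a negative exponent. The chain rule gives
\begin{align*}
R_kM&=\tfrac12\big[Qv_k'(\psi)-a\,v_k(\psi)/\psi\big]_--\big[\zeta^{k+1}M'\big]_-,\\
R_kC&=-\frac12\Big[\frac{v_k(\psi(\zeta))-v_k(\psi(\eta))}{\psi(\zeta)-\psi(\eta)}\Big]_--\big[(\zeta^{k+1}\partial_\zeta+\eta^{k+1}\partial_\eta)C\big]_- .
\end{align*}
The last terms in these two lines account for the sum over $n$ in (\ref{ward}). Write $C_k(\zeta)=\sum_jC_{kj}\zeta^{-j}$. The terms of order $0$, $1$ and $2$ in $u$ of (\ref{ward}) then reduce to
\begin{align*}
W_k1&=e_kM_k+\ind_{k=2}\,(C_{11}+M_1^2),\\
-\tfrac12\big[Qv_k'(\psi)-a\,v_k(\psi)/\psi\big]_-&=e_kC_k+\ind_{k=2}\,2M_1C_1,\\
\frac12\Big[\frac{v_k(\psi(\zeta))-v_k(\psi(\eta))}{\psi(\zeta)-\psi(\eta)}\Big]_-&=\ind_{k=2}\,2C_1(\zeta)C_1(\eta).
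\end{align*}
Expanding the logarithms, we find
$$M_1=-\frac{ab_1}2,\quad M_2=\frac{ab_1^2}4-\frac{(Q+a)b_2}2,\quad C_{11}=\frac{b_2}2,\quad C_1=\frac{[\psi]_-}2,\quad C_2=\frac{[\psi^2-2b_1\psi]_-}4 .$$
Recall that $e_1=-a^*$ and $e_2=-2(Q+a^*)$. The first line follows from $aa^*=4h$ and $(Q+a)(Q+a^*)=3Q^2+4h$. In the second line, both sides are equal to $-a^*[\psi]_-/2$ for $k=1$, and to
$$-\tfrac12(Q+a^*)[\psi^2]_-+\tfrac32a^*b_1[\psi]_-$$
for $k=2$. In the third line, both sides vanish for $k=1$ and are equal to $[\psi(\zeta)]_-[\psi(\eta)]_-/2$ for $k=2$.

Finally, the image of $\Phi$ contains $1$ and is stable under $W_1$ and $W_2$. So $\Phi$ is onto, by Lemma~\ref{unique}. The parts of degree $n$ of $\cF$ and $\cH$ have the same finite dimension, so $\Phi$ is a bijection.
\end{proof}

\begin{lemma}\label{cle1}
If a rotation-invariant law on shapes of hulls satisfies (\ref{I1}) and (\ref{I2}) with $\lambda$ real, then $c\le1$.
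\end{lemma}

\begin{proof}
By Lemma~\ref{tilt}, we are free to replace $h$ by any larger number without changing $c$. We rule out the two ranges $c^*\le1$ and $1<c^*<25$ in turn.

\medbreak
\noindent{\em Step 1: $c^*\le1$ is impossible.}
Write $Q=iq$ with $q\ge0$, and let $y=q+\sqrt{q^2+4}$. For a large integer $n$, take $a=2i(n-1)/y$. This corresponds to $h=(n-1)^2/y^2-q(n-1)/y$, which is real and as large as we wish.

Take $u_j=\alpha\zeta^{-j}$ with $\alpha=iy$. Since $C(\zeta,\zeta)=-\frac12\log\psi'(\zeta)$,
$$\Phi\big(e^{\alpha\sum_jX_j\zeta^{-j}}\big)=(\psi')^{\alpha Q/2-\alpha^2/4}\,(\psi/\zeta)^{-\alpha a/2}=\zeta^{1-n}\,\psi^{n-1}\psi'.$$
The coefficient of $\zeta^{-n}$ on the right is zero, because $\psi^{n-1}\psi'$ is a derivative and has no residue. The coefficient of $\zeta^{-n}$ in $e^{\alpha\sum X_j\zeta^{-j}}$ is a non-zero element of $\cF$. This contradicts the injectivity of $\Phi$.

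\medbreak
\noindent{\em Step 2: A Gaussian field.}
Suppose now that $1<c^*<25$. We take $Q\in(0,2)$ and $h\ge Q^2/4$, so that $a^*=\bar a$. Equip $\cF$ with the inner product for which $1$ has norm one and $\partial_n/(2n)$ is the adjoint of $X_n$. Then $\hat W_k$ is the adjoint of $\hat T_k$. By Lemmas~\ref{adjoint}, \ref{unique} and \ref{fock}, and by induction on the degree, $\Phi$ is an isometry. The $M_n$ and $C_{ij}$ are bounded random variables, so for finitely supported $u$ we can sum the exponential series. We get
\begin{equation}\label{iso}
\big\langle|e^{S(u)}|^2\big\rangle=\exp\Big(\sum_n\frac{|u_n|^2}{2n}\Big).
\end{equation}

The numbers $2C_{ij}$ are the Grunsky coefficients of $\psi$. Grunsky's inequality \cite{Pom} says that $|\sum2C_{ij}u_iu_j|\le\sum|u_n|^2/n$. Conditionally on $\psi$, we can therefore sample a sequence $(Z_n)$ of complex variables such that each $\Re\sum u_nZ_n$ is Gaussian with
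$$\hbox{mean }\ 2\Re\sum_nu_nM_n\qquad\hbox{and variance }\ \sum_n\frac{|u_n|^2}n+2\Re\sum_{i,j}C_{ij}u_iu_j .$$
By (\ref{iso}), the unconditional expectation of $\exp(\Re\sum u_nZ_n)$ is $\exp(\sum|u_n|^2/n)$. Hence
$$\phi(\zeta)=\Re\sum_nZ_n\zeta^{-n}$$
is a centered Gaussian field on $\{|\zeta|>1\}$, with covariance $-2\log|1-1/(\zeta\bar\eta)|$. In other words, it is the harmonic extension of the log-correlated field on the unit circle.

For $R>1$, let $\delta=1-R^{-2}$. Denote by $Y_R(\alpha)$ the conditional expectation, given $\psi$, of the average of $\delta^{\alpha^2}e^{\alpha\phi}$ on the circle $|\zeta|=R$. These averages have mean $1$. For $\alpha\in(0,1)$, they approximate a subcritical Gaussian multiplicative chaos, and they are uniformly integrable as $R\downarrow1$ (see \cite{Kah,Ber}). So the $Y_R(\alpha)$ also have mean $1$ and are uniformly integrable. By the definition of $(Z_n)$,
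$$Y_R(\alpha)=\delta^{\alpha^2/2}\int_{|\zeta|=R}|\psi'(\zeta)|^{\alpha Q-\alpha^2/2}\,\exp\Big(-\alpha\,\Re\Big(a\log\frac{\psi(\zeta)}\zeta\Big)\Big)\,\frac{|\de\zeta|}{2\pi R}.$$

\medbreak
\noindent{\em Step 3: $1<c^*<25$ is impossible.}
The origin is an interior point of the hull, so $\psi(\{1<|\zeta|<2\})$ has a finite area in the metric $|\de w|/|w|$. Thus $\log(\psi/\zeta)$ has a finite Dirichlet integral. By the Cauchy--Schwarz inequality for its Taylor series, it is $O(\sqrt{\log(1/\delta)})$ on $|\zeta|=R$, with a constant that depends on $\psi$.

Since $Q<2$, we can choose $Q/2<\alpha_1<\alpha_2<\min(1,Q)$. The exponent $\alpha Q-\alpha^2/2$ is increasing on $(0,Q)$, and $|\psi'|\le1/\delta$ by (\ref{distortion}). Therefore, almost surely as $R\downarrow1$,
$$Y_R(\alpha_2)\le\delta^{(\alpha_2-\alpha_1)(\alpha_1+\alpha_2-Q)+o(1)}\,Y_R(\alpha_1).$$
The exponent is positive and the variables $Y_R(\alpha_1)$ are tight. So $Y_R(\alpha_2)\to0$ in probability. This is impossible for a uniformly integrable family with mean $1$.

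We conclude that $c^*\ge25$, that is, $c\le1$.
\end{proof}

We can now settle Case 2. By Lemma~\ref{unique}, $P^1=P^2$. By Lemma~\ref{cle1}, $c=c(\kappa)$ for some $\kappa\in(0,4]$. Choose $s\ge0$ such that $\lambda+s\ge0$. By Lemma~\ref{tilt}, the laws proportional to $e^{-s\theta}P^1$ and to $e^{-(\lambda+s)\theta}P_\kappa$ both satisfy (\ref{I1}) and (\ref{I2}) with parameters $(c,\lambda+s)$. By Lemma~\ref{unique}, they are equal. So $P^1$ is proportional to $e^{-\lambda\theta}P_\kappa$. In particular, this last measure is finite, which means that $\lambda>\kappa/8-1$. This completes the proof of Proposition~\ref{key}.\qed

\end{document}
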